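\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sig}{\Sigma}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positive bases of skein algebras]{Khovanov homology on surfaces and positive bases of skein algebras}
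\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove D.~Thurston's conjecture that the bracelet basis of the Kauffman bracket skein algebra has positive structure constants, for all compact oriented surfaces including the closed ones. We also characterize the sequences of polynomials that give a positive basis, and find uncountably many. The proof rests on a vanishing theorem for Khovanov homology on surfaces, which we reduce to the annulus.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{APS} Asaeda--Przytycki--Sikora extended Khovanov homology \cite{Kh} to links in a thickened oriented surface $\Sig\times I$. The Euler characteristic of their theory is the class of the link in the Kauffman bracket skein algebra $\Sk(\Sig)$, whose product places one link above another. The basic case is the annulus, where the homology carries an action of $\sltwo$ \cite{GLW} and has a $U(1)\times U(1)$-equivariant extension due to Akhmechet \cite{Ak}. In both settings an essential circle is assigned a module with the two weights $\pm1$, and so behaves like $z+z^{-1}$. Sorting tensor powers of this module by weights, or by irreducible representations, leads to the two kinds of Chebyshev polynomials,
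\begin{equation}\label{eq:cheb}
T_n(z+z^{-1})=z^n+z^{-n},\qquad S_n(z+z^{-1})=z^n+z^{n-2}+\dots+z^{-n}\qquad(n\geq1).
\end{equation}
We normalize $T_0=S_0=1$.

A main motivation for link homology on surfaces has been a positivity problem for these polynomials; see \cite{Th,QW}. Let $P=(P_n)_{n\ge0}$ be a sequence in $\Z[X]$ with $P_n$ monic of degree $n$. To a multicurve $x$, made of $n_i$ parallel copies of each of the disjoint and pairwise non-isotopic curves $\gamma_i$, assign the element
\[
P_x=\prod_i P_{n_i}(\gamma_i)\in\Sk(\Sig).
\]
These elements form a basis of $\Sk(\Sig)$, which is called \emph{positive} if its structure constants lie in $\Z_{\geq0}[q^{\pm1}]$. The sequences $T$ and $S$ give the \emph{bracelet} and \emph{band} bases.

Positivity of bracelets goes back to conjectures of Fock--Goncharov \cite{FG}. Thurston \cite{Th} proved it at $q=1$ and conjectured it in general. For the closed torus it follows from a formula of Frohman--Gelca \cite{FrG}. Bousseau \cite{Bo} proved it for the four-punctured sphere and the once-punctured torus. Mandel--Qin \cite{MQ} treated surfaces with punctures or marked points, by identifying bracelets with the quantum theta bases of \cite{DM}. That approach uses the cluster structure coming from ideal triangulations, which a closed surface does not have. In another direction, Queffelec \cite{Qu} used $\mathfrak{gl}_2$ foams to prove positivity of bands. To our knowledge, the conjecture for bracelets has remained open for every closed surface of genus at least two.

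\begin{theorem}\label{thm:bracelets}
The bracelet basis of $\Sk(\Sig)$ is positive for every compact connected oriented surface $\Sig$.
\end{theorem}

L\^e \cite{Le} and L\^e--Thurston--Yu \cite{LTY} studied which other sequences can give a positive basis, and showed that such a sequence must lie between $T$ and $S$. We prove that, apart from an evident condition on products, there is no further obstruction. A \emph{positive combination} of polynomials will mean a linear combination with coefficients in $\Z_{\ge0}$.

\begin{definition}\label{def:admissible}
The sequence $P$ is \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} every $P_n$ is a positive combination of the $T_k$;
\item\label{A2} every $S_n$ is a positive combination of the $P_k$;
\item\label{A3} every product $P_mP_n$ is a positive combination of the $P_k$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
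Let $\Sig$ be a compact connected oriented surface other than the closed torus. Every admissible sequence gives a positive basis of $\Sk(\Sig)$. If $\Sig$ has positive genus or at least four boundary components, then no other sequence does.
\end{theorem}

The second sentence is the result of \cite{LTY}; our contribution is the first. Both $T$ and $S$ are admissible, so we obtain a single proof for bracelets and bands which uses neither cluster algebras nor foams. There are uncountably many other admissible sequences. They include, for every prime $p$, the characters of the simple $SL_2$-modules in characteristic $p$.

The proof has two steps. The first is homological. A generator of the APS complex labels each contractible circle of a resolution by $+1$ or $-1$. Let $\ell$ be the sum of these labels. The generator enters the Euler characteristic with the sign $(-1)^\ell$.

\begin{theorem}\label{thm:linear}
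Let $\Sig$ be as in Theorem \ref{thm:main}, and let $D$ be the diagram obtained by placing one multicurve above another, with the least possible number of crossings. Then the rational APS homology of $D$ is concentrated in degree $\ell=0$.
\end{theorem}

The idea of deducing positivity from a concentration statement of this kind is Queffelec's \cite{Qu}, and Theorem \ref{thm:linear} is a counterpart of his result on linear complexes of foams. Our proof is different. We extend Ng's Khovanov bound for Legendrian fronts \cite{Ng} to surfaces, by an induction in the spirit of \cite{Ng,Ru}. Negative curvature allows us to simplify any diagram other than a union of closed positive braids in annuli, and there we compute annular Khovanov homology directly.

The second step is an induction on intersection numbers, which reduces Theorem \ref{thm:main} to the product of two simple closed curves. It relies on a positivity property of the generating function of the $T_n$. A related property was used by Cho--Kim--Kim--Oh \cite{CKKO} to prove Laurent positivity of quantum traces.

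Section \ref{sec:skein} fixes conventions for skein algebras, and Section \ref{sec:APS} reviews APS homology and its $\sltwo$-actions. Theorem \ref{thm:linear} is proved in Section \ref{sec:vanishing}. Section \ref{sec:positive} contains the proofs of Theorems \ref{thm:bracelets} and \ref{thm:main}, followed by examples and questions.

\section{Some bases of skein algebras}\label{sec:skein}

\subsection{The skein algebra}

Let $R=\Z[q^{\pm1}]$ and $R_+=\Z_{\ge0}[q^{\pm1}]$. The $R$-module $\Sk(\Sig)$ is generated by isotopy classes of framed links in $\Sig\times I$, which we draw as diagrams on $\Sig$. The relations are
\[
[D]=q[D_0]+q^{-1}[D_1],\qquad [D\sqcup\bigcirc]=-(q^2+q^{-2})[D],
\]
where $D_0$ and $D_1$ are the $0$- and $1$-smoothings of one crossing of $D$. Punctures may be treated as boundary components.

A circle in $\Sig$ is \emph{trivial} if it bounds a disk and \emph{essential} otherwise. In particular, boundary-parallel circles can be essential. A \emph{curve} is an isotopy class of essential circles. A \emph{multicurve} is an isotopy class of a finite, possibly empty, disjoint union of essential circles. The classes $\br{x}$ of multicurves form an $R$-basis of $\Sk(\Sig)$ \cite{Pr}. Since $P_x-\br{x}$ is a combination of multicurves obtained from $x$ by deleting components, the $P_x$ form a basis as well. We write $i(\cdot,\cdot)$ for the geometric intersection number.

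Reflection in $I$ induces an anti-automorphism of $\Sk(\Sig)$ which inverts $q$ and fixes each $P_x$. Hence
\begin{equation}\label{eq:reverse}
P_xP_y\in\sum_w R_+P_w\quad\Longleftrightarrow\quad P_yP_x\in\sum_w R_+P_w .
\end{equation}

The disk and the sphere contain no essential circles, and all of our theorems are immediate for them. Except in the proof of Theorem \ref{thm:bracelets}, we assume from now on that
\[
\chi(\Sig)\le0\quad\text{and $\Sig$ is not the closed torus.}
\]

\subsection{Chebyshev polynomials}

With the normalization $T_0=1$, we have
\begin{equation}\label{eq:gen}
\sum_{n\ge0}S_n(X)t^n=\frac{1}{1-tX+t^2},\qquad
\sum_{n\ge0}T_n(X)t^n=\frac{1-t^2}{1-tX+t^2}.
\end{equation}
A polynomial in $\Z[X]$ is a positive combination of the $T_k$ exactly when its value at $z+z^{-1}$ has nonnegative coefficients. It follows that $T$ is admissible. So is $S$, by the Clebsch--Gordan rule. For any admissible sequence, \ref{A1} and \ref{A2} force $P_1=X$.

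\section{Khovanov homology on surfaces}\label{sec:APS}

\subsection{The APS complex}

We recall the complex $C(D)$ of \cite{APS}, with rational coefficients. Let $D$ be a diagram on $\Sig$ with $N$ crossings. A state $u\in\{0,1\}^N$ determines a collection of circles $D_u$. Assign the space $W=\Q\{w_+,w_-\}$ to each trivial circle and $V=\Q\{v_+,v_-\}$ to each essential circle. Then $C(D)$ is the direct sum over all states of the tensor products of these spaces.

The differential is the sum of the edge maps of the cube of resolutions, with the usual signs. For a merge, the nonzero terms of the edge map are
\begin{equation}\label{eq:merge}
w_+\otimes y,\ y\otimes w_+\mapsto y\quad(y\in V\text{ or }y\in W),\qquad v_\pm\otimes v_\mp\mapsto w_- .
\end{equation}
For a split, they are
\begin{equation}\label{eq:split}
\begin{aligned}
W\to W\otimes W&\colon& w_+&\mapsto w_+\otimes w_-+w_-\otimes w_+,\quad w_-\mapsto w_-\otimes w_-,\\
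V\to V\otimes W&\colon& v_\pm&\mapsto v_\pm\otimes w_-,\\
W\to V\otimes V&\colon& w_+&\mapsto v_+\otimes v_-+v_-\otimes v_+.
\end{aligned}
\end{equation}
A saddle involving three essential circles, or taking one circle to one circle, is assigned the zero map.

A generator in the state $u$ has three gradings:
\begin{itemize}
\item $\ell$ is the number of labels $w_+$ minus the number of labels $w_-$;
\item $j=N-2|u|-2\ell$, where $|u|$ is the number of $1$-smoothings;
\item the weight $\lambda$, in the free abelian group on the set of curves, has a summand $\pm\gamma$ for every circle of class $\gamma$ labeled $v_\pm$.
\end{itemize}
The differential lowers $\ell$ by one and preserves $j$ and $\lambda$. We write $H_{\ell,j,\lambda}(D)$ for the homology, and $H_\ell(D)$ for its sum over $j$ and $\lambda$. It is invariant, with all three gradings, under the second and third Reidemeister moves \cite{APS}. When $\Sig$ is an annulus it is annular Khovanov homology.

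For any crossing, $C(D_1)$ is a subcomplex of $C(D)$ with quotient $C(D_0)$, and there is no shift in $\ell$. Thus
\begin{equation}\label{eq:LES}
H_\ell(D_0)=H_\ell(D_1)=0\quad\Longrightarrow\quad H_\ell(D)=0.
\end{equation}
Exchanging all labels $+$ and $-$ turns \eqref{eq:merge} into the transpose of \eqref{eq:split}. So if $\overline D$ is obtained by changing every crossing of $D$, then
\begin{equation}\label{eq:mirror}
H_\ell(\overline D)\cong H_{-\ell}(D)^*.
\end{equation}

\subsection{Actions of $\sltwo$}

Introduce a variable $z_\gamma$ for every curve $\gamma$. Let $\ch$ be the $R$-linear map on $\Sk(\Sig)$ which sends the multicurve with $n_i$ copies of $\gamma_i$ to $\prod_i(z_{\gamma_i}+z_{\gamma_i}^{-1})^{n_i}$. It is injective. Expanding $[D]$ as a sum over states gives
\begin{equation}\label{eq:euler}
\ch[D]=\sum_{\ell,j,\lambda}(-1)^\ell q^jz^\lambda\dim H_{\ell,j,\lambda}(D).
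\end{equation}

The next lemma is the construction of \cite{GLW}, performed once for each curve. As in \cite{GLW,Ak}, parallel circles are treated in an alternating manner.

\begin{lemma}\label{lem:sl2}
If $H_\ell(D)=0$ for all $\ell\neq0$, then $[D]$ is an $R_+$-linear combination of the elements $S_x$.
\end{lemma}

\begin{proof}
Fix a curve $\gamma$ and orient it. Since $\Sig$ is not a torus, two disjoint circles of class $\gamma$ cobound a unique annulus. The circles of class $\gamma$ in a state therefore lie side by side, and we number them $1,2,\dots$ from left to right.

A nonzero edge map either preserves the essential circles up to isotopy, or it creates or destroys two of them. In the second case, the saddle together with the disk bounded by the trivial circle forms an annulus that contains no other essential circle. So the two circles are isotopic and consecutive, and the parities of the positions of all other circles are unchanged.

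Let $e,f$ be the operators on $V$ with $ev_-=v_+$, $fv_+=v_-$ and $ev_+=fv_-=0$. Put
\[
e_\gamma=\sum_r(-1)^re^{(r)},\qquad f_\gamma=\sum_r(-1)^rf^{(r)},
\]
where the superscript means that the operator acts on the $r$-th circle of class $\gamma$. The operators $e\otimes1-1\otimes e$ and $f\otimes1-1\otimes f$ kill $v_+\otimes v_-+v_-\otimes v_+$, and the merge map $V\otimes V\to W$ vanishes on their images. Hence $e_\gamma$ and $f_\gamma$ commute with the differential. They preserve $\ell$ and $j$, and they generate an action of $\sltwo$ whose weight is the coefficient of $\gamma$ in $\lambda$. The actions for different curves commute.

Thus $\bigoplus_\lambda H_{0,j,\lambda}(D)$ is a finite-dimensional representation of a finite product of copies of $\sltwo$. The highest weight of an irreducible summand is the weight of some generator, so it is a multicurve $x$. The character of that summand is $\ch S_x$. The lemma now follows from \eqref{eq:euler}.
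\end{proof}

\section{A vanishing theorem}\label{sec:vanishing}

\subsection{Preliminaries in the annulus}

By a \emph{closed positive braid} we mean the closure, in an annulus, of a word in letters $\sigma_1,\sigma_2,\dots$, where the $0$-smoothing of the crossing $\sigma_i$ is the identity braid. The following fact is standard, and we include its proof.

\begin{lemma}\label{lem:words}
Using braid relations and cyclic rotation, every positive word can be changed into a word which either contains some $\sigma_i\sigma_i$ or has no repeated letter.
\end{lemma}

\begin{proof}
First consider a word $\sigma_iw\sigma_i$, where the letters of $w$ have indices greater than $i$. We claim that relations among letters of index at least $i$ will produce either a square or a word with only one $\sigma_i$. By downward induction on $i$, applied repeatedly to consecutive occurrences of $\sigma_{i+1}$, we may assume that $w$ contains $\sigma_{i+1}$ at most once. If it does not occur, the two letters $\sigma_i$ can be made adjacent. If $w=w'\sigma_{i+1}w''$, the word equals $w'\sigma_{i+1}\sigma_i\sigma_{i+1}w''$. This proves the claim.

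Now take a cyclic word, and let $\sigma_i$ be its repeated letter of least index. Since $\sigma_{i-1}$ occurs at most once, some interval between consecutive occurrences of $\sigma_i$ does not contain it. Letters of index at most $i-2$ can be commuted out of that interval. The claim then produces a square, or lowers the number of letters $\sigma_i$ without changing the number of any earlier letter. This process terminates.
\end{proof}

\begin{lemma}\label{lem:coxeter}
Let $D$ be a closed positive braid with no repeated letter. Then $H_\ell(D)=0$ for $\ell<0$.
\end{lemma}

\begin{proof}
The complex is a tensor product over the connected components of the diagram. We may therefore assume that there are $n$ strands and that each of $\sigma_1,\dots,\sigma_{n-1}$ occurs once. Every edge of the cube is then a merge. States correspond to compositions $n=b_1+\dots+b_p$, in which a block of $b$ consecutive strands forms a single circle. This circle is essential exactly when $b$ is odd.

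Consider the commutative graded algebra
\[
A=\Q[v_+,v_-,\tau]/(v_+^2,v_-^2),\qquad\deg v_\pm=1,\quad\deg\tau=2.
\]
For $b=2r+1$, identify $A_b$ with $V$ using the basis $\tau^rv_\pm$. For $b=2r>0$, identify $A_b$ with $W$ by $w_+=\tau^r$ and $w_-=\tau^{r-1}v_+v_-$. The multiplication of $A$ is then given by \eqref{eq:merge}. All sign assignments on a cube give isomorphic complexes, so $C(D)$ is the degree $n$ part of the normalized bar complex of $A$.

On $A_{b_1}\otimes\dots\otimes A_{b_p}$ we have $\ell=p-d$, where $d$ is the total degree in $v_+$ and $v_-$. Now $\Tor^A(\Q,\Q)$ is the tensor product of the corresponding groups for $\Q[v_+]/(v_+^2)$, $\Q[v_-]/(v_-^2)$ and $\Q[\tau]$. The first two are supported in $d=p$, and the third in $d=0$ and $p\in\{0,1\}$. Hence the homology lies in degrees $\ell\in\{0,1\}$.
\end{proof}

\subsection{Marked diagrams}

A \emph{face} of a diagram $D$ is a component of $\Sig\setminus D$. An \emph{edge} is a component of the complement of the crossings in $D$. Since $\chi(\Sig)\le0$, a face with positive Euler characteristic is an open disk.

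Four corners of faces meet at each crossing. The $0$-smoothing joins two opposite corners by a band, and we call these the \emph{$0$-corners}. The other two are the \emph{$1$-corners}. Each smoothing rounds off the two corners that it does not join. Let $a(f)$ be the number of $0$-corners of the face $f$.

\begin{lemma}\label{lem:kink}
Suppose that $D$ has a disk face whose only corner is a $0$-corner. Let $D_0$ be the $0$-smoothing of $D$ at that crossing. Then $H_\ell(D)\cong H_{\ell-1}(D_0)$.
\end{lemma}

\begin{proof}
The diagram $D_1$ is isotopic to $D_0$ together with a small trivial circle, so $C(D_1)=C(D_0)\otimes W$. By \eqref{eq:split}, the edge map sends $y$ to $y\otimes w_-$ modulo $C(D_0)\otimes w_+$. Hence $C(D_0)\otimes w_+$ is a subcomplex of $C(D)$ with acyclic quotient.
\end{proof}

\begin{definition}
A \emph{marking} of $D$ is a finite set of points on the edges of $D$, each with a normal direction. Let $m(f)$ be the number of marks pointing into the face $f$ minus the number pointing out of $f$. The \emph{curvature} of $f$ is
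\[
\kappa(f)=2\chi(f)-a(f)-m(f).
\]
The marking is \emph{nonpositive} if $\kappa(f)\le0$ for every face.
\end{definition}

Marks play the role of the cusps of a Legendrian front. Two marks on the same edge which point to opposite sides can be deleted without changing any curvature. Deleting a single mark raises the curvature of the face it points into by at most one, and does not raise the curvature of any other face.

Let $D$ be a marked diagram and choose a crossing. We give $D_0$ the same marks as $D$. We give $D_1$ the marks of $D$ and two \emph{new marks}, one on each arc of the smoothing, pointing into the rounded $0$-corners.

\begin{lemma}\label{lem:additive}
The curvature of a face of $D_0$ or $D_1$ is the sum of the curvatures of the faces of $D$ that it contains. In particular, these markings are nonpositive if the marking of $D$ is.
\end{lemma}

\begin{proof}
Adding a band lowers the total of $2\chi$ by two. For $D_0$, this is offset by the loss of the two $0$-corners joined by the band. For $D_1$, it is offset by the two new marks pointing out of the band, and each rounded $0$-corner is replaced by an inward mark. The count is the same if several of the four corners belong to one face.
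\end{proof}

\begin{proposition}\label{prop:bound}
If $D$ has a nonpositive marking with $c$ marks, then $H_\ell(D)=0$ for $\ell<-c/2$.
\end{proposition}

\begin{proof}
We induct on the number of crossings, and then on the number of components. The claim holds for the empty diagram.

\smallskip\noindent
\emph{Case 1: some face $f$ has $2\chi(f)>a(f)$.} Then $f$ is a disk, $a(f)\le1$, and $m(f)\ge2-a(f)\geq 1$.

Suppose that $f$ has no corners. It is then bounded by a crossingless trivial circle, which carries at least two marks. Delete this circle and its marks to obtain $D'$. The two faces adjacent to the circle merge and their curvatures add, so $D'$ has a nonpositive marking with at most $c-2$ marks. Since $H_\ell(D)=H_{\ell-1}(D')\oplus H_{\ell+1}(D')$, the claim follows.

Suppose instead that $f$ has corners. Choose a side of the polygon $f$ that carries a mark pointing into $f$. If both ends of this side are $0$-corners of $f$, then they are the same corner, because $a(f)\le1$. So $f$ has only one corner, and the claim follows from Lemmas \ref{lem:kink} and \ref{lem:additive}.

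Otherwise one end of the side is a $1$-corner of $f$, and we smooth that crossing. In $D_1$ the side continues along one of the arcs of the smoothing. The new mark on this arc points away from the band, while the chosen mark points to the side of the band. We may delete both. Now $D_0$ and $D_1$ each have a nonpositive marking with $c$ marks, and \eqref{eq:LES} applies.

\smallskip
If Case 1 does not occur, then the empty marking is nonpositive. In the remaining cases we use this marking, and show that $H_\ell(D)=0$ for $\ell<0$.

\smallskip\noindent
\emph{Case 2: some face $f$ with a $0$-corner has $\kappa(f)<0$.} Smooth the crossing at such a corner. The empty marking of $D_0$ is nonpositive. The face of $D_1$ containing $f$ has negative curvature by Lemma \ref{lem:additive}, so we may delete the new mark pointing into the chosen corner. This leaves a nonpositive marking of $D_1$ with one mark, and so $H_\ell(D_1)=0$ for $\ell<-1/2$. Since $\ell$ is an integer, \eqref{eq:LES} gives the claim.

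\smallskip\noindent
\emph{Case 3: every face with a $0$-corner has curvature zero.} Each such face has $2\chi=a>0$, so it is a disk with exactly two $0$-corners. Consider the state in which all crossings are $0$-smoothed. By Lemma \ref{lem:additive} it has no disk face, and hence no trivial circle. In this state, the faces of $D$ with $0$-corners are joined cyclically by bands. They form annuli, and each crossing lies on an arc spanning one of these annuli.

Every circle of the state has two sides, so the annuli fit together into chains. A chain that closed up would make $\Sig$ a torus. Therefore $D$ is a disjoint union of closed positive braids, in disjoint annuli with essential cores. Here we count a crossingless circle as a braid with one strand. The empty marking of any diagram of this form is nonpositive, and its complex is the tensor product of the annular complexes of the braids.

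Apply Lemma \ref{lem:words} to each braid. This changes neither the homology nor the number of crossings. If no braid has a repeated letter, we are done by Lemma \ref{lem:coxeter}. Otherwise some braid contains $\sigma_i\sigma_i$, and we smooth one of these two crossings. By induction $H_\ell(D_0)=0$ for $\ell<0$. In $D_1$, the bigon between the two crossings has become a disk whose only corner is a $0$-corner. Lemma \ref{lem:kink} gives $H_\ell(D_1)\cong H_{\ell-1}(D_{10})$, where $D_{10}$ is the $0$-smoothing of $D_1$ at the other crossing. By Lemma \ref{lem:additive}, $D_{10}$ has a nonpositive marking with two marks. So $H_{\ell-1}(D_{10})=0$ for $\ell<0$, and \eqref{eq:LES} completes the proof.
\end{proof}

\subsection{Products of multicurves}

\begin{corollary}\label{cor:corners}
Suppose that every disk face of $D$ has at least two $0$-corners and at least two $1$-corners. Then $H_\ell(D)=0$ for $\ell\ne0$.
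\end{corollary}

\begin{proof}
Changing every crossing exchanges the two kinds of corners. So the empty marking is nonpositive for both $D$ and $\overline D$. Apply Proposition \ref{prop:bound} and \eqref{eq:mirror}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $D$ be the diagram of $x$ above $y$. No component is trivial, so every disk face is a polygon whose sides lie alternately on $x$ and $y$. It is not a bigon. Indeed, a bigon with distinct vertices would allow us to remove two crossings. A bigon with both corners at one crossing would give two homotopic circles crossing exactly once, which is impossible on an oriented surface.

Each side of the polygon is the overstrand at both of its ends or the understrand at both of its ends. Hence the corners at its two ends are of different kinds. The polygon therefore has at least two corners of each kind, and Corollary \ref{cor:corners} applies.
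\end{proof}

Together with Lemma \ref{lem:sl2}, this gives the only consequence that we will use.

\begin{corollary}\label{cor:two curves}
For any two curves $\gamma$ and $\beta$, the product $\gamma\beta$ is an $R_+$-linear combination of the elements $S_x$.
\end{corollary}

\section{Positive bases}\label{sec:positive}

Fix an admissible sequence $P$, and let
\[
\Pos=\sum_xR_+P_x\subset\Sk(\Sig).
\]
We must show that $\Pos$ is closed under multiplication. Note that every $S_x$ lies in $\Pos$, by \ref{A2}.

\subsection{Multiplication by a curve}

For a curve $\gamma$, let $F_k^\gamma$ be the span of the multicurves $x$ with $i(\gamma,x)\le k$. We call $i(\gamma,x)$ the \emph{level} of $x$. Deleting components does not raise the level, so the $P_x$ of level at most $k$ form a basis of $F^\gamma_k$. If a diagram meets $\gamma$ in $k$ points, then so do all of its resolutions. Hence
\begin{equation}\label{eq:filtration}
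F^\gamma_kF^\gamma_{k'}\subset F^\gamma_{k+k'}.
\end{equation}
In particular, multiplication by $\gamma\in F_0^\gamma$ preserves each $F_k^\gamma$.

\begin{lemma}\label{lem:leading}
For each $k>0$ there are mutually inverse permutations $x\mapsto x^+$ and $x\mapsto x^-$ of the multicurves of level $k$, such that
\[
\gamma P_x\equiv q^kP_{x^+}+q^{-k}P_{x^-}\pmod{F^\gamma_{k-1}}.
\]
\end{lemma}

\begin{proof}
Put $x$ in minimal position with $\gamma$, so that it meets an annular neighborhood $U$ of $\gamma$ in $k$ spanning arcs. Place $\gamma$ above $x$. The two constant states replace these arcs by arcs that shift the endpoints cyclically by one step, in opposite directions. Call the results $x^+$ and $x^-$. They agree with $x$ outside $U$, so by the bigon criterion \cite[Section 1.2]{FM} they are in minimal position with $\gamma$. They are thus multicurves of level $k$. Any other state has an arc in $U$ with both ends on the same boundary circle, so it contributes an element of $F^\gamma_{k-1}$. Therefore
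\[
\gamma\br{x}\equiv q^k\br{x^+}+q^{-k}\br{x^-}\pmod{F^\gamma_{k-1}}.
\]
This formula shows that $x^\pm$ depend only on the isotopy class of $x$. The two operations are inverse to each other by construction.

Write $x=y\sqcup w$, where $w$ consists of the components disjoint from $\gamma$. Then $x^\pm=y^\pm\sqcup w$, and every component of $y$ or $y^\pm$ has positive level. Deleting such a component lowers the level. So modulo $F^\gamma_{k-1}$ we have $P_x\equiv\br{y}P_w$ and $P_{x^\pm}\equiv\br{y^\pm}P_w$. Multiply the displayed formula for $y$ by $P_w$ and use \eqref{eq:filtration}.
\end{proof}

The next lemma passes from a curve to a polynomial in that curve without increasing the level.

\begin{lemma}\label{lem:resolvent}
Let $\gamma$ be a curve, and suppose that $\gamma P_x\in\Pos$ for all $x$ with $i(\gamma,x)\le k$. Then $P_n(\gamma)P_x$ and $P_xP_n(\gamma)$ lie in $\Pos$, for all $n$ and all $x$ with $i(\gamma,x)\le k$.
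\end{lemma}

\begin{proof}
By \eqref{eq:reverse} it suffices to consider $P_n(\gamma)P_x$. If $x$ has level zero, the claim follows from \ref{A3}. If $x$ has positive level, then by \ref{A1} it suffices to show that $T_n(\gamma)P_x\in\Pos$ for all $n$.

Let $L$ be the matrix of left multiplication by $\gamma$ on $F_k^\gamma$, in the basis $\{P_x\}$. Write $L=B+Y$, where $B$ preserves the level and $Y$ strictly lowers it. By hypothesis, the entries of $Y$ lie in $R_+$. On level zero, $B$ is multiplication by $\gamma$. On a level $r>0$, Lemma \ref{lem:leading} gives
\[
B=M+M^{-1},\qquad MP_x=q^rP_{x^+},
\]
and both $M$ and $M^{-1}$ have entries in $R_+$.

Consider the formal power series
\[
G=(1-tB+t^2)^{-1}=\sum_{n\ge0}S_n(B)t^n.
\]
Its coefficients have entries in $R_+$. On positive levels this holds because $S_n(B)=M^n+M^{n-2}+\dots+M^{-n}$, and on level zero it follows from \ref{A2} and \ref{A3}. By \eqref{eq:gen},
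\[
\sum_{n\ge0}T_n(L)t^n=(1-t^2)\,(G^{-1}-tY)^{-1}=\sum_{s\ge0}(tGY)^s\,(1-t^2)G .
\]
Apply this identity to $P_x$. Since $x$ has positive level,
\[
(1-t^2)GP_x=P_x+\sum_{n\ge1}t^n(M^n+M^{-n})P_x
\]
has coefficients in $\Pos$. Applying $tGY$ preserves this property. Hence $T_n(L)P_x\in\Pos$ for all $n$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be admissible. We prove the following statement by induction on $k$:
\begin{equation}\label{eq:star}
\gamma P_x\in\Pos\quad\text{for every curve $\gamma$ and every multicurve $x$ with $i(\gamma,x)\le k$.}\tag{$*_k$}
\end{equation}
The case $k=0$ follows from \ref{A3}, since $P_1=X$. Let $k\geq1$ and assume $(*_{k-1})$. By Lemma \ref{lem:resolvent},
\begin{equation}\label{eq:hyp}
(\Pos\cap F^\beta_{k-1})\cdot P_n(\beta)\subset\Pos\quad\text{for every curve $\beta$ and every $n$.}
\end{equation}

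Suppose that $i(\gamma,x)=k$, and let $x$ consist of $n_r\ge1$ copies of $\beta_r$, for $r=1,\dots,s$. Then
\[
\sum_rn_r\,i(\gamma,\beta_r)=k.
\]
Order the curves so that $i(\gamma,\beta_1)$ is largest, and set
\[
y_r=\gamma\,P_{n_1}(\beta_1)\cdots P_{n_r}(\beta_r).
\]
If $i(\gamma,\beta_1)<k$, then $y_1\in\Pos$ by \eqref{eq:hyp}. Otherwise $n_1=1$ and $y_1=\gamma\beta_1$, which lies in $\Pos$ by Corollary \ref{cor:two curves} and \ref{A2}.

For $r\ge2$ we have $i(\gamma,\beta_r)\le k/2<k$. The curves $\beta_1,\dots,\beta_{r-1}$ are disjoint from $\beta_r$, so \eqref{eq:filtration} gives $y_{r-1}\in F^{\beta_r}_{k-1}$. By \eqref{eq:hyp}, if $y_{r-1}$ lies in $\Pos$ then so does $y_r$. Hence $\gamma P_x=y_s\in\Pos$, which proves $(*_k)$.

Lemma \ref{lem:resolvent} now shows that $P_n(\gamma)\Pos\subset\Pos$ for all $\gamma$ and $n$. Each $P_x$ is a product of elements $P_n(\gamma)$, so the basis is positive.

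Conversely, suppose that $\Sig$ has positive genus or at least four boundary components, and that a sequence $P$ gives a positive basis. The main theorem of \cite{LTY} states that $P$ then satisfies \ref{A1} and \ref{A2}. Condition \ref{A3} follows by expanding $P_m(\gamma)P_n(\gamma)$ for any one curve $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bracelets}]
The sequence $T$ is admissible, so Theorem \ref{thm:main} covers every surface except the closed torus. There, the nonempty multicurves correspond to the nonzero pairs $\pm(a,b)\in\Z^2$. Write $T_{(a,b)}$ for the bracelet, and set $T_{(0,0)}=2$. Up to replacing $q$ by $q^{-1}$, the formula of \cite{FrG} reads
\[
T_{(a,b)}T_{(c,d)}=q^{ad-bc}\,T_{(a+c,b+d)}+q^{bc-ad}\,T_{(a-c,b-d)},
\]
and its coefficients are positive.
\end{proof}

\begin{remark}
The closed torus must be excluded from Theorem \ref{thm:main}, since $T$ is the only sequence that gives a positive basis there \cite{LTY}. On every other surface, the proof applies without change if a different admissible sequence is chosen for each curve. For example, one may use bracelets on nonseparating curves and bands on separating ones.
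\end{remark}

\subsection{More admissible sequences}

For a sequence $Q$ and an integer $b\ge2$, define a new sequence $\Phi_bQ$ by
\[
(\Phi_bQ)_{bk+a}=S_a\cdot(Q_k\circ T_b),\qquad k\ge0,\quad 0\le a<b.
\]

\begin{proposition}\label{prop:radix}
If $Q$ is admissible, then so is $\Phi_bQ$. There are uncountably many admissible sequences.
\end{proposition}

\begin{proof}
The value of $S_a\cdot(Q_k\circ T_b)$ at $z+z^{-1}$ has nonnegative coefficients, which gives \ref{A1}. Substituting $z+z^{-1}$ also verifies the identity
\begin{equation}\label{eq:radix}
S_{bk+a}=S_a\cdot(S_k\circ T_b)+S_{b-2-a}\cdot(S_{k-1}\circ T_b),\qquad 0\le a<b,
\end{equation}
where $S_{-1}=0$. Together with \ref{A2} for $Q$, it gives \ref{A2} for $\Phi_bQ$.

A product of two members of $\Phi_bQ$ has the form $S_aS_{a'}\cdot\big((Q_kQ_{k'})\circ T_b\big)$. By the Clebsch--Gordan rule and \eqref{eq:radix}, $S_aS_{a'}$ is a sum of terms $S_{a''}\cdot(S_{k''}\circ T_b)$ with $a''<b$. Each $S_{k''}Q_kQ_{k'}$ is a positive combination of members of $Q$. This proves \ref{A3}.

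Now take any integers $b_1,b_2,\ldots\ge2$. The $n$-th member of $\Phi_{b_1}\cdots\Phi_{b_r}S$ is independent of $r$ once $b_1\cdots b_r>n$. Each instance of \ref{A1}--\ref{A3} involves only finitely many members, so the limiting sequence $P$ is admissible. We recover $b_1$ as the least $n$ with $P_n\neq S_n$. The polynomials $P_{b_1k}$ then determine the limiting sequence for $b_2,b_3,\dots$. So different choices give different sequences.
\end{proof}

When every $b_r$ equals a prime $p$, Steinberg's tensor product theorem identifies the limiting sequence with the characters of the simple $SL_2$-modules in characteristic $p$. Thus each prime gives a positive basis of $\Sk(\Sig)$, for every $\Sig$ other than the closed torus.

Theorem \ref{thm:main} turns the classification of positive bases into a problem about polynomials in one variable.

\begin{question}
Is every admissible sequence obtained from $S$ or $T$ by finitely many operations $\Phi_b$, or as a limit of such sequences?
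\end{question}

Theorem \ref{thm:linear} realizes the coefficients of a product of two multicurves as dimensions of homology groups. For the bases $P_x$, however, the final induction takes place in the skein algebra.

\begin{question}
Are the structure constants of the basis attached to a prime $p$ composition multiplicities in a link homology theory over a field of characteristic $p$?
\end{question}

\end{document}
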